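# The energy-critical Schrödinger equation outside a star-shaped obstacle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and scattering, for all data of finite energy, for the defocusing quintic Schrödinger equation outside any compact $C^1$ star-shaped obstacle in $\mathbb R^3$, with Dirichlet boundary conditions. The theorem also covers convex polyhedra and some obstacles that are not star-shaped. The large-data result was previously known for smooth strictly convex obstacles. The proof builds on Planchon's bilinear virial estimate and controls the obstacle through the boundary flux. It needs no parametrix or dispersive estimate for the Dirichlet flow.

## 1. Introduction

Let $\Theta\subset\mathbb R^3$ be compact, with $\Omega=\mathbb R^3\setminus\Theta$ a Lipschitz domain. Let $\nu$ be the unit normal pointing into $\Omega$. We study
$$
i\partial_tu+\Delta u=F(u):=|u|^4u,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in H:=\dot H^1_0(\Omega). \tag{1.1}
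$$
Here $\Delta$ is the Dirichlet Laplacian and $\|f\|_H=\|\nabla f\|_2$. The energy is $E(u)=\int\frac12|\nabla u|^2+\frac16|u|^6$.

A *solution* on an interval $I$ is a function $u\in C(I;H)$ with $F(u)\in L^1_{\rm loc}(I;H)$ that satisfies Duhamel's formula. This includes every Duhamel solution in $C_tH\cap L^4_{t,\rm loc}L^\infty_x$.

### Previous results

- On $\mathbb R^3$, all finite-energy solutions are global and scatter. This is due to Bourgain [3] for radial data and to Colliander, Keel, Staffilani, Takaoka and Tao [5] in general.
- Li, Smith and Zhang [13] treated radial data outside a ball. Killip, Visan and Zhang [11] treated arbitrary data outside a **smooth strictly convex** obstacle. To my knowledge this is the best previous large-data result for (1.1).
- Outside smooth non-trapping obstacles, Ivanovici and Planchon [8] proved local well-posedness and small-data scattering. Blair, Smith and Sogge [2] gave another proof of well-posedness.
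- Outside smooth star-shaped obstacles, large-data scattering was known for the subcritical nonlinearities $|u|^{p-1}u$, $3\le p<5$, by Planchon and Vega [16] and by [8].

The endpoint $p=5$ remained open for star-shaped obstacles, even for global existence. As explained in [11], a concave part of the boundary can refocus a wave, so the dispersive estimate fails and a solution might concentrate again and again. For the critical wave equation, the recent profile decomposition of Lafontaine and Laurent [12] excludes such refocusing by hypothesis.

### The new result

We make two assumptions.

**(H1)** $\partial\Omega$ is contained in a finite union of compact pieces of $C^1$ graphs.

**(H2)** There is a real function $a$, smooth near $\overline\Omega$, with $|\partial^\beta a|\lesssim\langle x\rangle^{1-|\beta|}$ on $\Omega$ for $1\le|\beta|\le4$, such that
$$
\nabla^2a\ge0\ \text{ and }\ \Delta^2a\le0\ \text{ in }\Omega,\qquad \partial_\nu a\ge\kappa>0\ \text{ a.e. on }\partial\Omega .
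$$

**Theorem 1.** *Assume (H1) and (H2). For every $u_0\in H$, equation (1.1) has a unique global solution. It conserves energy, depends continuously on $u_0$ on compact time intervals, and satisfies*
$$
\|F(u)\|_{L^1(\mathbb R;H)}+\|u\|_{L^{10}(\mathbb R\times\Omega)}\le C(\Omega,E(u_0)).
$$
*There are $u_\pm\in H$ such that $\|u(t)-e^{it\Delta}u_\pm\|_H\to0$ as $t\to\pm\infty$.*

The hypotheses hold in the following cases.

1. **Every $C^1$ star-shaped obstacle.** Suppose $x\cdot\nu\ge0$. Choose $q\in C_c^\infty(\mathbb R^3)$ with $\partial_\nu q\ge1$, by mollifying a defining function. Since $\nabla^2\langle x\rangle\ge\langle x\rangle^{-3}$ and $\Delta^2\langle x\rangle=-15\langle x\rangle^{-7}$, the weight $a=\langle x\rangle+\varepsilon q$ works for small $\varepsilon$.
2. **Every polyhedron star-shaped with respect to a ball**, in particular every convex polyhedron. Centre the ball at $0$ and take $a=|x|$.
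3. **Some obstacles that are not star-shaped.** Take $\Theta=\{\mu\le h(\theta)\}$ in prolate spheroidal coordinates with foci $\pm p$, where $h$ is smooth and positive on the sphere, and $a=|x-p|+|x+p|$. This includes dumbbells with thin necks.

The case of a general non-trapping obstacle is not settled here.

### Method

Planchon [15], building on [16] and on Dodson [6], flattens the weight in the bilinear virial identity at the wavelength of the lower frequency. This bounds $\|v\nabla u\|_{L^2_{t,x}}$ on any domain in terms of the data and the boundary flux $\iint|\partial_\nu u|^2$. In Section 3 we turn this into a scale-invariant quintilinear estimate.

We then apply the same principle, that the boundary matters only through its flux, to the nonlinear equation. A Morawetz inequality bounds the flux from above (Section 5). When the flux is small, the theorem of [5] bounds the number of concentrations (Section 6). Thus refocusing is allowed, but repeated refocusing costs flux. Section 7 uses almost conservation of mass to rule out the remaining cascade to high frequencies.

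The nested intervals in Section 7 follow Bourgain [3] and Tao [17]. Frequency-localized Morawetz and mass estimates appear in [5], and Lemma 4.1 is in the spirit of Dodson's long-time Strichartz estimates [7].

## 2. Preliminaries

Functions on $\Omega$ are extended by zero, $\Delta_0$ is the Laplacian of $\mathbb R^3$, and $\langle f,h\rangle=\int f\bar h$. The letters $K,L,M,N,R$ denote powers of $2$. Mixed norms are written $L^p_tL^q_x=L^pL^q$.

Apart from Lemma 6.2, the geometry enters our estimates only through $\kappa$, the bounds $|\nabla a|\lesssim1$ and $|\Delta a|\lesssim|x|^{-1}$, and
$$
|\partial\Omega\cap B(x,r)|\lesssim r^2. \tag{2.1}
$$
These are invariant under dilation. We may therefore rescale $u$ to $N^{-1/2}u(N^{-2}t,N^{-1}x)$ on $N\Omega$ without changing constants. Summing over unit cubes, (2.1) gives
$$
\|w\|_{L^2(\partial\Omega)}\lesssim\|w\|_{H^2(\mathbb R^3)}. \tag{2.2}
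$$

**Frequency projections.** Let $\varphi\in C_c^\infty(-2,2)$ be even, nonincreasing on $\mathbb R_+$, and equal to $1$ on $[0,1]$. Put $P_{\le N}=\varphi(\sqrt{-\Delta}/N)$, $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. We write $u_N=P_Nu$ and $u_{>N}=P_{>N}u$. A function has *frequency $N$* if its spectrum for $\sqrt{-\Delta}$ lies in $[N/2,2N]$.

For even $\chi\in C_c^\infty(\mathbb R)$ we have the standard kernel bound
$$
|\chi(\sqrt{-\Delta}/N)(x,y)|\lesssim k_N(x-y),\qquad k_N(z):=N^3\langle Nz\rangle^{-4}. \tag{2.3}
$$
It holds on any open set. To see this, write $\chi(\lambda)=e^{-\lambda^2}\tilde\chi(\lambda)e^{-\lambda^2}$, dominate the Dirichlet heat kernel by the free one, and use finite propagation speed for $\tilde\chi$. It gives uniform $L^p$ bounds, Bernstein's inequalities, and
$$
|v(x)|^2\lesssim\int k_N(x-y)|v(y)|^2\,dy\qquad\text{if $v$ has frequency }N. \tag{2.4}
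$$

**Rellich's identity.** Let $\mathcal D=\{v\in H^1_0(\Omega):\Delta v\in L^2\}$. For $v\in\mathcal D$ one has $\partial_\nu v\in L^2(\partial\Omega)$ and
$$
\Delta_0v=\Delta v+\partial_\nu v\,dS. \tag{2.5}
$$
For real vector fields $h$ that are bounded in $C^1$,
$$
2\operatorname{Re}\int_\Omega\Delta v\;h\cdot\nabla\bar v=\int_\Omega\big(\operatorname{div}h\,|\nabla v|^2-2\operatorname{Re}\,\partial_jh_k\,\partial_jv\,\partial_k\bar v\big)-\int_{\partial\Omega}h\cdot\nu\,|\partial_\nu v|^2 .
$$
These facts are classical, also for Lipschitz domains [14, Ch. 5], [9]. Locally, $v$ is an $H^2$ function plus a harmonic function whose gradient has an $L^2$ nontangential maximal function, and this justifies the divergence theorem.

Let $b$ be real with bounded derivatives of orders $1$ to $4$. Put $\mathcal A_b=2\nabla b\cdot\nabla+\Delta b$, which is skew-symmetric on $H^1_0$. Rellich's identity gives
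$$
Q_b(v):=-\operatorname{Re}\langle\Delta v,\mathcal A_bv\rangle=\int_\Omega\Big(2\nabla^2b(\nabla v,\nabla\bar v)-\tfrac12\Delta^2b\,|v|^2\Big)+\int_{\partial\Omega}\partial_\nu b\,|\partial_\nu v|^2 .
$$
Write $j_v=\operatorname{Im}(\bar v\nabla v)$. If $v\in W^{1,1}_t\mathcal D$ and $(i\partial_t+\Delta)v=G$, then
$$
\frac d{dt}\int\nabla b\cdot j_v=Q_b(v)+\operatorname{Re}\langle G,\mathcal A_bv\rangle. \tag{2.6}
$$
By (H2), $Q_a(v)\ge\kappa\|\partial_\nu v\|_{L^2(\partial\Omega)}^2$. By Hardy's inequality, $\|\mathcal A_av\|_2\lesssim\|\nabla v\|_2$. In particular, for $f$ of frequency $N$,
$$
\|\partial_\nu e^{it\Delta}f\|_{L^2(\mathbb R\times\partial\Omega)}^2\lesssim N\|f\|_2^2. \tag{2.7}
$$

We also use Caccioppoli's inequality, obtained by testing $\Delta v$ against $|\zeta|^2v$:
$$
\int|\zeta|^2|\nabla v|^2\le4\int|v|^2|\nabla\zeta|^2+2\int|\zeta|^2|v||\Delta v|. \tag{2.8}
$$

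**Lemma 2.1.** *For $v\in\mathcal D$,*
$$
\|\partial_\nu v\|_{L^2(\partial\Omega)}^2+\|\nabla v\|_3^2\lesssim\|\nabla v\|_2\|\Delta v\|_2 .
$$

*Proof.* The first term is at most $Q_a(v)/\kappa\lesssim\|\Delta v\|_2\|\nabla v\|_2$. For the second, (2.5) gives, for any $\lambda>0$,
$$
\nabla v=\nabla(\lambda^2-\Delta_0)^{-1}(\lambda^2v-\Delta v-\partial_\nu v\,dS).
$$
The kernel of $\nabla(\lambda^2-\Delta_0)^{-1}$ is $O(|x|^{-2}e^{-\lambda|x|/2})$. Under (2.1), convolution with $|x|^{-2}$ maps $L^{3/2}(\mathbb R^3)$ to $L^2(dS)$ by Adams's trace inequality [1, §7.2]. By duality it maps $L^2(dS)$ to $L^3(\mathbb R^3)$. Hence
$$
\|\nabla v\|_3\lesssim\lambda^{1/2}\|\nabla v\|_2+\lambda^{-1/2}\|\Delta v\|_2+\|\partial_\nu v\|_{L^2(\partial\Omega)}.
$$
Optimize in $\lambda$. ∎

## 3. Bilinear and quintilinear estimates

A *linear wave* is a function $e^{it\Delta}f$. The next proposition is a form of the estimates in [15, 16]. We give the proof because our boundary is only Lipschitz.

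**Proposition 3.1.** *Let $u,v$ be linear waves of frequencies $N\ge M$ respectively, with $H$ norms at most $1$. Then*
$$
\|u\|_{L^4L^4}\lesssim N^{-3/4},\qquad\|v\nabla u\|_{L^2L^2}+\|u\nabla v\|_{L^2L^2}\lesssim N^{-1/2}.
$$

*Proof.* Normalize instead so that $\|u\|_2=\|v\|_2=1$. Let $b(z)=(r^2+|z|^2)^{1/2}$ and
$$
\mathcal M(t)=\iint\nabla b(x-y)\cdot\big(j_u(x)|v(y)|^2-|u(x)|^2j_v(y)\big)\,dx\,dy .
$$
Then $|\mathcal M|\lesssim N$. In the formulas below, $u$ is evaluated at $x$, $v$ at $y$, and $b$ at $x-y$. By (2.6) and $\partial_t|u|^2=-2\operatorname{div}j_u$,
$$
\mathcal M'=\iint\Big[2|v|^2\nabla^2b(\nabla u,\nabla\bar u)+2|u|^2\nabla^2b(\nabla v,\nabla\bar v)-4\nabla^2b(j_u,j_v)-\Delta^2b\,|u|^2|v|^2\Big]+\mathcal B,
$$
where $|\mathcal B|\le\|\partial_\nu u\|_{L^2(\partial\Omega)}^2+\|\partial_\nu v\|_{L^2(\partial\Omega)}^2$. By (2.7), $\int|\mathcal B|\,dt\lesssim N$.

The first three terms have a nonnegative sum by Cauchy–Schwarz. Also $-\Delta^2b=15r^4(r^2+|z|^2)^{-7/2}$ is $8\pi$ times an approximate identity. Taking $v=u$ and $r\to0$ gives $\|u\|_{L^4L^4}^4\lesssim N$.

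Next, integrating by parts once in each variable turns the fourth term into $\iint\nabla^2b(\nabla|u|^2,\nabla|v|^2)$. Therefore
$$
\mathcal M'=2\iint\nabla^2b(\Psi,\bar\Psi)+\mathcal B,\qquad\Psi=\bar v(y)\nabla u(x)+u(x)\nabla\bar v(y).
$$
Take $r=1/M$. Then $\nabla^2b\ge M^{-2}k_M$, so $\iiint k_M(x-y)|\Psi|^2\lesssim M^2N$. By (2.8) with $\zeta=k_M(x-\cdot)^{1/2}$ and the $L^4$ bound,
$$
\iiint k_M|u(x)|^2|\nabla v(y)|^2\lesssim\iiint k_M|u(x)|^2\big(M^2|v|^2+|v||\Delta v|\big)(y)\lesssim M^2(MN)^{1/2}.
$$
Thus $\iiint k_M|v(y)|^2|\nabla u(x)|^2\lesssim M^2N$, and (2.4) gives $\|v\nabla u\|_{L^2L^2}^2\lesssim M^2N$. Finally, (2.8) with $\zeta=u$ and the $L^4$ bound give the same estimate for $u\nabla v$. ∎

For a tuple $\mathbf N=(N_0,\dots,N_5)$, let $N_{\min}$ and $N_{\max}$ be the smallest and largest of its six entries, and put $\sigma=N_{\min}/N_{\max}$. In estimates we always relabel so that $N_1\le\dots\le N_5$; complex conjugates play no role. For $\theta>0$ and any $M$,
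$$
\sum_{N_{\min}\le M\le N_{\max}}\sigma^\theta\lesssim_\theta1,\qquad\sum_{\mathbf N}\sigma^\theta\prod_{i=1}^5y^{(i)}_{N_i}\lesssim_\theta\prod_{i=1}^5\|y^{(i)}\|_{\ell^5}. \tag{3.1}
$$
For the second bound, fix the ratios $N_i/N_0$ and apply Hölder's inequality.

**Proposition 3.2.** *Let $u_1,\dots,u_5$ be linear waves of frequencies $N_1,\dots,N_5$, with $H$ norms at most $1$. Let $G=u_1\bar u_2u_3\bar u_4u_5$. Then*
$$
\|P_{N_0}G\|_{L^1H}\lesssim\sigma^{1/20}.
$$

*Proof.* Proposition 3.1, Bernstein's inequality and Lemma 2.1 give
$$
\|u_i\|_{L^4L^q}\lesssim N_i^{-3/q}\quad(4\le q\le\infty),\qquad\|u_i\|_{L^\infty L^\infty}+\|\nabla u_i\|_{L^\infty L^3}\lesssim N_i^{1/2}.
$$
We first claim that
$$
\|\nabla G\|_{L^1L^2}\lesssim(N_1/N_5)^{1/2}. \tag{3.2}
$$
If the derivative falls on $u_1$, put $\nabla u_1$ in $L^\infty L^3$, $u_5$ in $L^4L^6$, and the rest in $L^4L^\infty$. Otherwise put $u_4\nabla u_5$, or $u_5\nabla u_i$ with $2\le i\le4$, in $L^2L^2$. Then put $u_1$ in $L^\infty L^\infty$ and the other two factors in $L^4L^\infty$. This proves (3.2).

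Also $\|G\|_{L^1L^2}\lesssim\|u_5\|_{L^\infty L^2}\lesssim1/N_5$, so $\|P_{N_0}G\|_{L^1H}\lesssim N_0/N_5$. With (3.2), this settles the case $N_0\le N_5$.

Now let $N_0>N_5=:\lambda$. We claim that
$$
\|\Delta G\|_{L^1L^{3/2}}\lesssim\lambda^{1/2}(\lambda/N_1)^{7/4}. \tag{3.3}
$$
For a term containing $\Delta u_i$, put that factor in $L^\infty L^2$, one other in $L^4L^6$, and three in $L^4L^\infty$.

For a term containing $\nabla u_i\cdot\nabla u_j$, tile $\mathbb R^3$ by cubes $Q$ of side $1/\lambda$ and write $v^\sharp=|v|+\lambda^{-2}|\Delta v|$. Lemma 2.1 applied to a cutoff of $v$, together with (2.8), gives $\|\nabla v\|_{L^3(Q)}\lesssim\lambda^{3/2}\|v^\sharp\|_{L^2(3Q)}$. Sum over $Q$ using $\ell^4\cdot\ell^2\subset\ell^{3/2}$ to get
$$
\|\nabla u_i\cdot\nabla u_j\|_{L^4L^{3/2}}\lesssim\lambda^{9/4}\|u_i^\sharp\|_{L^4L^4}\|u_j^\sharp\|_{L^\infty L^2}\lesssim\lambda^{9/4}N_1^{-7/4}.
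$$
The other three factors go in $L^4L^\infty$. This proves (3.3).

Since $G(t)\in H^1_0$, we have $\Delta P_{N_0}G=P_{N_0}\Delta G$. Bernstein's inequality and (3.3) give
$$
\|P_{N_0}G\|_{L^1H}\lesssim(N_5/N_0)^{1/2}(N_5/N_1)^{7/4}.
$$
Take the geometric mean of this bound and (3.2), with weights $1/10$ and $9/10$. ∎

## 4. Local theory and long-time estimates

For a compact interval $J$, let $X(J)$ be the space of $u\in C(J;H)$ with
$$
\|u\|_X=\|u\|_{L^\infty H}+\|(i\partial_t+\Delta)u\|_{L^1H}<\infty .
$$
Duhamel's formula writes $u_N$ as a superposition of linear waves with sharp time cutoffs. By Minkowski's inequality, (2.7) and Propositions 3.1 and 3.2 therefore hold for such functions, with $\|u_N\|_X$ in place of the $H$ norm of the data. Also $\sum_N\|u_N\|_X^2\lesssim\|u\|_X^2$. By (3.1),
$$
\|u^{(1)}\bar u^{(2)}u^{(3)}\bar u^{(4)}u^{(5)}\|_{L^1H}\lesssim\prod_i\|u^{(i)}\|_X, \tag{4.1}
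$$
and the dyadic expansion of the product converges absolutely in $L^1H$.

**Local well-posedness.** Fix $r>0$, small in terms of $\|u_0\|_H$. Choose a linear wave $\ell$ with compact spectrum in $(0,\infty)$ and $\|u_0-\ell(0)\|_H<r/4$. For $w,w'$ in the ball of radius $r$ in $X(J)$,
$$
\|F(\ell)\|_{L^1H}\le C_\ell|J|,\qquad\|F(\ell+w)-F(\ell+w')\|_{L^1H}\le\big(C_\ell|J|+C(\|u_0\|_H)\,r\big)\|w-w'\|_X .
$$
Terms linear in $w$ are estimated using $\ell\in L^\infty L^\infty$ and $\nabla\ell\in L^\infty L^3$. Terms of higher order are estimated by (4.1).

A contraction gives a solution $u=\ell+w$ on a short interval $J\ni0$, with the same interval and Lipschitz dependence for nearby data. Any solution has $\|u-\ell\|_{X(J)}\le r$ for short enough $J$, which gives uniqueness.

If $F(u)\in L^1([0,T^*);H)$ on the maximal forward interval, then $e^{-it\Delta}u(t)$ converges in $H$. Hence $T^*=\infty$ and $u$ scatters.

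**Energy conservation.** Duhamel's formula gives $\frac d{dt}\frac12\|\nabla u\|_2^2=\operatorname{Im}\langle\nabla F(u),\nabla u\rangle$. With $P=P_{\le L}P_{>1/L}$,
$$
\frac d{dt}\frac16\|Pu\|_6^6=\operatorname{Re}\langle F(Pu),\,i\Delta Pu-iPF(u)\rangle .
$$
As $L\to\infty$, $F(Pu)\to F(u)$ in $L^1H$ by (4.1). The second entry converges boundedly in $H^*$ at each time. So the right side tends to $-\operatorname{Im}\langle\nabla F(u),\nabla u\rangle$ in $L^1_t$, and energy is conserved.

**Notation.** From now on $u$ is a solution with energy at most $E$, and $J$ is a compact subinterval of its lifespan. Constants may depend on $E$ and $\Omega$, but not on $u$ or $J$. Define
$$
T_{\mathbf N}=\|P_{N_0}(u_{N_1}\bar u_{N_2}u_{N_3}\bar u_{N_4}u_{N_5})\|_{L^1(J;H)},\qquad g_N(J)=\sum_{\mathbf N:\,N_0=N}T_{\mathbf N},
$$
$$
g(J)=\sum_Ng_N(J)<\infty,\qquad A(J,M)=\sum_N\min(1,M/N)^{5/4}g_N(J).
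$$
These quantities are scale invariant. They are time integrals, hence additive and continuous in $J$. The function $A(J,M)$ is nondecreasing in $M$, tends to $0$ as $M\to0$ and to $g(J)$ as $M\to\infty$, and satisfies $A(J,2M)\le2^{5/4}A(J,M)$.

We have $\|F(u)\|_{L^1(J;H)}\le g(J)$ and $\|u\|_{L^{10}L^{10}}^{10}\le\|F(u)\|_{L^\infty L^{6/5}}\|F(u)\|_{L^1L^6}$. So Theorem 1 follows once we prove
$$
g(J)\le C(\Omega,E). \tag{4.2}
$$

With all norms taken over $J$, put
$$
c_N=\|u_N\|_{L^\infty H}\lesssim1,\qquad x_N=c_N+g_N,\qquad z_N=N^{3/4}\|u_N\|_{L^4L^4}.
$$
Then $\|u_N\|_X\le x_N$, and for every $t\in J$,
$$
c_N\le\|u_N(t)\|_H+g_N,\qquad z_N\lesssim x_N,\qquad z_N^4\lesssim1+g_N. \tag{4.3}
$$
For the last bound, cut $J$ into at most $1+g_N$ intervals on which $g_N\le1$.

We have two bounds on $T_{\mathbf N}$:
$$
T_{\mathbf N}\lesssim\sigma^{1/20}\prod_{i=1}^5x_{N_i}, \tag{4.4}
$$
$$
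T_{\mathbf N}\lesssim\frac{N_0}{N_5}\min\Big(1,\frac{N_0}{N_4}\Big)^{3/4}z_{N_1}z_{N_2}z_{N_3}z_{N_4}c_{N_5}. \tag{4.5}
$$
The first is Proposition 3.2. For the second, put $u_{N_5}$ in $L^\infty L^2$ and the three lowest factors in $L^4L^\infty$. Put $u_{N_4}$ either in $L^4L^\infty$ or in $L^4L^4$, and in the latter case use Bernstein's inequality from $L^{4/3}$ to $L^2$.

**Lemma 4.1.** *Let $\delta=1/2020$. If $A(J,M)\le\Lambda$ and $N_{\min}\le M$, then*
$$
\min(1,M/N_0)\,T_{\mathbf N}\lesssim_\Lambda\sigma^\delta .
$$

*Proof.* We have $x_N+z_N^4\lesssim_\Lambda\max(1,N/M)^{5/4}$. If $N_5\le M$, use (4.4).

Let $N_5>M$. If $N_0\le M$, then (4.5) gives
$$
T_{\mathbf N}\lesssim_\Lambda\frac M{N_5}\max(1,N_4/M)^{1/2}\le(M/N_5)^{1/2}.
$$
If $N_0>M$, then $N_1\le M$, and (4.5) gives
$$
\frac M{N_0}T_{\mathbf N}\lesssim_\Lambda\frac M{N_5}(N_5/M)^{15/16}.
$$
In both cases $\min(1,M/N_0)T_{\mathbf N}\lesssim_\Lambda(M/N_5)^{1/16}$. On the other hand, (4.4) gives $T_{\mathbf N}\lesssim_\Lambda\sigma^{1/20}(N_5/M)^{25/4}$. Take the geometric mean with weights $100/101$ and $1/101$. ∎

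## 5. An upper bound for the flux

Since $\|\partial_\nu u_N\|_{L^2(J\times\partial\Omega)}\lesssim N^{-1/2}x_N$, the series $\partial_\nu u_{>M}:=\sum_{N>M}\partial_\nu u_N$ converges in $L^2(J\times\partial\Omega)$. Set
$$
\Phi_M(J)=\int_J\int_{\partial\Omega}|\partial_\nu u_{>M}|^2\,dS\,dt .
$$

**Proposition 5.1.** *If $A(J,M)\le3$, then $\Phi_M(J)\lesssim1/M$.*

*Proof.* Let $v=u_{>M}$, so that $\|v\|_2\lesssim1/M$ and $\|\nabla v\|_2\lesssim1$. Apply (2.6) with $b=a$ to $P_{\le L}v$ and let $L\to\infty$. This gives
$$
\kappa\,\Phi_M(J)\le\frac CM-\int_J\operatorname{Re}\langle P_{>M}F(u),\mathcal A_av\rangle\,dt .
$$
Write
$$
P_{>M}F(u)=F(v)+P_{>M}\big(F(u)-F(v)\big)-P_{\le M}F(v).
$$
For almost every $t$ we have $F(v)\in L^{6/5}\cap H\subset L^2$, and
$$
\operatorname{Re}\langle F(v),\mathcal A_av\rangle=\tfrac23\int\Delta a\,|v|^6\ge0 .
$$
For the second term, Lemma 4.1 and (3.1) give
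$$
\|P_{>M}(F(u)-F(v))\|_{L^1L^2}\lesssim\sum_{N_1\le M<N_0}\frac{T_{\mathbf N}}{N_0}\lesssim\frac1M,
$$
and $\|\mathcal A_av\|_2\lesssim1$. By skew-symmetry of $\mathcal A_a$, the third term contributes at most
$$
C\|P_{\le M}F(v)\|_{L^1H}\|v\|_{L^\infty L^2}\lesssim\frac1M\sum_{N\le M}g_N\lesssim\frac1M .\qquad∎
$$

## 6. Repeated concentration costs flux

We use the following theorem from [5]. *For every $V_0\in\dot H^1(\mathbb R^3)$, the equation $(i\partial_t+\Delta_0)V=F(V)$ has a unique solution $V\in C(\mathbb R;\dot H^1)$ with $V(0)=V_0$. It conserves energy, satisfies $\|V\|_{L^{10}L^{10}}\le C(E)$ when its energy is at most $E$, and $e^{-it\Delta_0}V(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.* We call such a $V$ a *Euclidean solution*.

Uniqueness of weak solutions was proved recently by Chen, Holmer and Shen [4], also by choosing a time of nearly maximal energy. We include a proof of the version we need.

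**Lemma 6.1.** *Let $I$ be an open interval. Let $U:I\to\dot H^1(\mathbb R^3)$ be bounded and weakly continuous, and suppose $(i\partial_t+\Delta_0)U=F(U)$ in distributions. Then $U$ is the restriction of a Euclidean solution.*

*Proof.* Suppose first that $\limsup_{t\to t_0}\|\nabla(U(t)-U(t_0))\|_2^2\le\varepsilon_0$, where $\varepsilon_0$ is a small absolute constant. Let $V$ be the Euclidean solution with $V(t_0)=U(t_0)$, and let $Z=U-V$.

On a short interval $J$ around $t_0$, $Z$ is small in $L^\infty L^6$. Also $V=V_1+V_2$, with $V_1$ small in $L^\infty L^6$ and $V_2$ a fixed bounded function. Since $F(U)-F(V)\in L^\infty L^{6/5}$, the endpoint Strichartz estimate [10] shows that $Y=\|Z\|_{L^2L^6\cap L^\infty L^2}$ is finite and
$$
Y\lesssim\big(\|Z\|_{L^\infty L^6}^4+\|V_1\|_{L^\infty L^6}^4+|J|\,\|V_2\|_\infty^4\big)Y .
$$
So $U=V$ near $t_0$.

Let $\mathcal P\subset I$ be the relatively closed set of times near which $U$ is not a Euclidean solution. On each component of $I\setminus\mathcal P$, $U$ equals a single Euclidean solution. By weak continuity this remains true at the endpoints that lie in $I$.

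Suppose $\mathcal P\ne\emptyset$. Then each component has an endpoint in $\mathcal P$, so $\sup_IE(U)=\sup_{\mathcal P}E(U)$. Choose $t_0\in\mathcal P$ with $E(U(t_0))>\sup_IE(U)-\varepsilon_0/2$. Weak continuity and weak lower semicontinuity of the $L^6$ norm give
$$
\limsup_{t\to t_0}\tfrac12\|\nabla(U(t)-U(t_0))\|_2^2\le\limsup_{t\to t_0}E(U(t))-E(U(t_0))\le\varepsilon_0/2 .
$$
By the first part, $t_0\notin\mathcal P$, a contradiction. ∎

The next lemma is the only place where (H1) is used.

**Lemma 6.2.** *Let $\Omega_n=N_n\Omega$ and $x_n\in\mathbb R^3$. After passing to a subsequence, there is a finite union $\Gamma$ of planes through $0$ such that, whenever $\hat\psi\in C_c^\infty(\mathbb R^3\setminus\Gamma)$,*
$$
\sup_n\int_{\mathbb R}\int_{\partial\Omega_n}|(e^{it\Delta_0}\psi)(x-x_n)|^2\,dS\,dt<\infty .
$$

*Proof.* Put $y_n=x_n/N_n$. For each piece $\Sigma$ in (H1), let $p_n\in\Sigma$ be a point nearest to $y_n$, and let $d_n=|y_n-p_n|$. Along a subsequence, $p_n\to p$, and either $\inf d_n>0$ or $d_n\to0$. Let $\Gamma$ be the union of the tangent planes $T_p\Sigma$, regarded as linear subspaces.

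Choose $\varepsilon>0$ so that $\operatorname{supp}\hat\psi$ makes an angle greater than $2\varepsilon$ with $\Gamma$. Let $\mathcal G$ be the cone of vectors making an angle at least $\varepsilon$ with $\Gamma$.

By nonstationary phase, $e^{it\Delta_0}\psi(z)$ decays rapidly in $|t|+|z|$ unless $z/2t$ is close to $\operatorname{supp}\hat\psi$. In that region it is $O(\langle t\rangle^{-3/2})$. Hence
$$
\int_{\mathbb R}|e^{it\Delta_0}\psi(z)|^2\,dt\lesssim\langle z\rangle^{-4}+\mathbf 1_{\mathcal G}(z)|z|^{-2}.
$$
The first term has bounded surface integral by (2.1). The surface integral of the second is dilation invariant, so it suffices to bound
$$
\int_\Sigma\mathbf 1_{\mathcal G}(x-y_n)\,|x-y_n|^{-2}\,dS .
$$
This is immediate if $\inf d_n>0$.

If $d_n\to0$, choose $r$ so that all chords of $\Sigma\cap B(p,r)$ make an angle less than $\varepsilon/2$ with $T_p\Sigma$. For large $n$, the region outside $B(p,r)$ contributes $O(r^{-2})$. Inside it, $x-y_n\in\mathcal G$ forces $d_n\le|x-y_n|\le Cd_n/\varepsilon$. That region contributes $O(\varepsilon^{-2})$. Each individual term of the sequence is finite, so the lemma follows. ∎

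Define the set of concentration times
$$
B_N(J,\rho)=\Big\{t\in J:\ \sup_xN\|u(t)\|_{L^2(B(x,1/N))}>\rho\Big\}.
$$

**Proposition 6.3.** *For each $\rho>0$ there is $C_1=C_1(\rho,E)$ with the following property. For every $\Lambda$ there is $\eta\in(0,1)$ such that*
$$
A(J,N)\le\Lambda,\quad M\le\eta N,\quad N\Phi_M(J)\le\eta\quad\Longrightarrow\quad N^2|B_N(J,\rho)|\le C_1 .
$$

It is essential that $C_1$ does not depend on $\Lambda$.

*Proof.* Rescale to $N=1$. Consider solutions $u^n$ on $J_n\times\Omega_n$, where $\min J_n=0$, $|J_n|\ge1$, and
$$
A(J_n,1)\le\Lambda,\qquad M_n\to0,\qquad\Phi_{M_n}(J_n)\to0 .
$$
It suffices to show that $\liminf_n|B_1(J_n,\rho)|\le C(\rho,E)$ for every such sequence.

Put $v^n=P_{>M_n}u^n$. By (2.5), on $J_n\times\mathbb R^3$,
$$
(i\partial_t+\Delta_0)v^n=P_{>M_n}F(u^n)+\partial_\nu v^n\,dS. \tag{6.1}
$$
Let $\mathcal C_n=\{(t,x)\in J_n\times\mathbb R^3:\|u^n(t)\|_{L^2(B(x,1))}>\rho\}$. A *frame* is a sequence $(t_n,x_n)\in\mathcal C_n$. We pass to subsequences freely.

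*Step 1: each frame gives a nonzero Euclidean solution.* By Bernstein's inequality,
$$
\|u^n-v^n\|_\infty\lesssim M_n^{1/2},\qquad\|P_{\le M_n}F(u^n)\|_\infty\lesssim M_n^{5/2}.
$$
By (2.2), the boundary term in (6.1) tends to $0$ in $L^2H^{-2}$. Thus $v^n$ is bounded in $L^\infty\dot H^1$, and $\partial_tv^n$ is bounded in $L^\infty H^{-1}+L^2H^{-2}$.

Extend $v^n$ outside $J_n$ by its endpoint values. By Rellich's theorem and Arzelà–Ascoli,
$$
v^n(t_n+\cdot,x_n+\cdot)\to U\quad\text{in }C_{\rm loc}(\mathbb R;L^5_{\rm loc}).
$$
We can pass to the limit in (6.1). By Lemma 6.1 and weak continuity, $U$ agrees with a Euclidean solution $V$ on the limit of the intervals $J_n-t_n$.

This solution has energy at most $E$, and $\|V(0)\|_{L^2(B(0,1))}\ge\rho$. By Sobolev's inequality and energy conservation,
$$
\inf_t\|\nabla V(t)\|_2\ge c(\rho)>0 .
$$

*Step 2: this solution is visible in the initial data.* Let $W$ be the weak limit in $\dot H^1(\mathbb R^3)$ of $(e^{it_n\Delta_0}v^n(0))(\cdot+x_n)$. We claim that
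$$
\|\nabla W\|_2\ge c(\rho). \tag{6.2}
$$
If $t_n\to\tau<\infty$, then $W=e^{i\tau\Delta_0}V(-\tau)$ and the claim follows.

Suppose $t_n\to\infty$. Take $\psi$ as in Lemma 6.2 and put $w_n(t,x)=(e^{i(t-t_n)\Delta_0}\psi)(x-x_n)$. For fixed $\tau>0$, (6.1) gives
$$
\Big|\big[\langle v^n,w_n\rangle\big]_0^{t_n-\tau}\Big|\le C_\psi\Phi_{M_n}(J_n)^{1/2}+\sum_{\mathbf N}\int_0^{t_n-\tau}|\langle P_{N_0}G^n_{\mathbf N},w_n\rangle|\,dt, \tag{6.3}
$$
where $G^n_{\mathbf N}$ is the product of five dyadic pieces of $u^n$ appearing in $T_{\mathbf N}$. The first term tends to $0$.

To treat the sum, we claim that for $G$ of frequency $L$,
$$
|\langle G,w_n(t)\rangle|\lesssim_\psi\min(L^{1/2},L^{-3/2})\|G\|_H. \tag{6.4}
$$
For $L\le1$, write $w_n=\Delta_0w'$ with $w'$ bounded in $H^2$. By (2.5),
$$
\langle G,w_n\rangle=\langle\Delta G,w'\rangle+\int_{\partial\Omega_n}\partial_\nu G\,\overline{w'} .
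$$
For $L\ge1$, write $G=\Delta G'$. By (2.5),
$$
\langle G,w_n\rangle=\langle G',\Delta_0w_n\rangle-\int_{\partial\Omega_n}\partial_\nu G'\,\overline{w_n}.
$$
In both cases (6.4) follows from Lemma 2.1 and (2.2).

By (6.4) and $A(J_n,1)\le\Lambda$, the tuples with $N_0=L$ contribute $O_{\psi,\Lambda}(\min(L^{1/2},L^{-1/4}))$ to (6.3). For fixed $N_0$, Lemma 4.1 with $M=N_0$ gives a summable majorant for $T_{\mathbf N}$. So, up to an arbitrarily small error that is uniform in $n$ and $\tau$, only finitely many tuples matter.

For a fixed tuple, $G^n_{\mathbf N}$ is bounded in $L^1L^1$: put one factor in $L^\infty L^\infty$ and four in $L^4L^4$. Also $\|w_n(t)\|_\infty\lesssim\tau^{-3/2}$ for $t\le t_n-\tau$. So that tuple contributes $O(\tau^{-3/2})$.

Let $n\to\infty$ and then $\tau\to\infty$ in (6.3). We obtain
$$
\langle W,\psi\rangle=\lim_{\tau\to\infty}\langle e^{i\tau\Delta_0}V(-\tau),\psi\rangle .
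$$
The admissible $\psi$ are dense in $\dot H^{-1}$. Since $V$ scatters, $W$ is the strong limit of $e^{i\tau\Delta_0}V(-\tau)$. This proves (6.2).

*Step 3: counting.* Suppose that $m$ frames $(t_n^j,x_n^j)$ have mutual space-time distances tending to infinity. The operators $\mathcal U_n^jf=(e^{it_n^j\Delta_0}f)(\cdot+x_n^j)$ are unitary on $\dot H^1$, and $\mathcal U_n^j(\mathcal U_n^k)^{-1}\rightharpoonup0$ for $j\ne k$. Bessel's inequality and (6.2) give
$$
m\,c(\rho)^2\le\sum_j\|\nabla W^j\|_2^2\le\limsup_n\|\nabla v^n(0)\|_2^2\le2E .
$$
Take such a family with $m$ maximal over all subsequences. Along its subsequence, $\mathcal C_n$ stays within a bounded distance of the $m$ frames, since otherwise we could add a frame.

By the locally uniform convergence in Step 1,
$$
\limsup_n|B_1(J_n,\rho)|\le\sum_{j=1}^m\Big|\Big\{t:\sup_x\|V^j(t)\|_{L^2(B(x,1))}\ge\rho/2\Big\}\Big|\lesssim\rho^{-10}\sum_{j=1}^m\|V^j\|_{L^{10}L^{10}}^{10}.
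$$
The right side is bounded in terms of $\rho$ and $E$ only. ∎

**Proposition 6.4.** *For each $\varepsilon>0$ there are $C$ and $\eta\in(0,1)$ such that, for all $J$ and all $M\le\eta N$,*
$$
g_N(J)\le2\varepsilon A(J,N)+C\big(1+N\Phi_M(J)\big).
$$

*Proof.* We first find $\rho$ and $C'$, depending on $\varepsilon$, such that
$$
g_N(J)\le\varepsilon\big(1+A(J,N)\big)+C'N^2|B_N(J,\rho)|. \tag{6.5}
$$
Rescale to $N=1$ and cut $J$ into at most $1+A(J,1)$ intervals with $A(\cdot,1)\le1$. Consider one of them.

By Lemma 4.1, for $R$ large the tuples with an entry outside $[1/R,R]$ contribute at most $\varepsilon/2$ to $g_1$. For each remaining tuple, the integrand of $T_{\mathbf N}$ is $O_R(1)$ at all times.

If $t\notin B_1(J,\rho)$, then (2.3) gives $\|u_{N_1}(t)\|_\infty\lesssim_R\rho$. The integrand is then $O_R\big(\rho\prod_{i=2}^5\|u_{N_i}(t)\|_4\big)$, whose integral is $O_R(\rho)$ by (4.3). Choosing $\rho$ small and summing over the intervals proves (6.5).

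Now let $C_2=\varepsilon+C'C_1(\rho,E)$ and $\Lambda=C_2/\varepsilon$. Take $\eta$ from Proposition 6.3. Cut $J$ into at most $1+A(J,N)/\Lambda$ intervals $J'$ with $A(J',N)\le\Lambda$.

- If $N\Phi_M(J')\le\eta$, then (6.5) and Proposition 6.3 give $g_N(J')\le\varepsilon A(J',N)+C_2$.
- Otherwise $g_N(J')\le\Lambda\le(\Lambda/\eta)N\Phi_M(J')$.

Summing over $J'$ finishes the proof. ∎

## 7. Proof of Theorem 1

**Lemma 7.1.** *There are $c_*,C_*>0$ such that, whenever $g(J)>1$, some frequency $N$ satisfies*
$$
g_N(J)\ge c_*,\qquad A(J,N)\le C_*. \tag{7.1}
$$

*Proof.* Choose $M$ with $1\le A(J,M)\le3$. By Proposition 5.1, $\Phi_M(J)\lesssim1/M$.

Let $Y=\sup_{N\ge M}(M/N)g_N$, which is finite. For $N\ge M$,
$$
A(J,N)\le3+Y\frac NM\Big(2+\sum_{j\ge1}2^{-j/4}\Big)\le3+8Y\frac NM .
$$
Proposition 6.4 with $\varepsilon=1/32$ gives $(M/N)g_N\le Y/2+C$ for $N\ge M/\eta$. For $M\le N<M/\eta$ we have $g_N\le3\eta^{-5/4}$. Hence $Y\lesssim1$.

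It follows that $\sum_{N>RM}(M/N)^{5/4}g_N\lesssim R^{-1/4}$. Fix $R$ so that this sum is at most $1/2$, and put $M'=RM$. Then
$$
\sum_{N\le M'}g_N\ge\tfrac12,\qquad A(J,M')\lesssim1 .
$$
Use Lemma 4.1 for the tuples with $N_5>M'$, and (4.4) for the others. By (3.1),
$$
\sum_{N\le M'}g_N^{1/2}\le\sum_{N_0\le M'}T_{\mathbf N}^{1/2}\lesssim1+\sum_{N\le M'}x_N^{5/2}\lesssim1 .
$$
The last step uses $x_N\le\|u_N(t)\|_H+2g_N$ for a fixed $t\in J$. Comparing the last two displays gives $\sup_{N\le M'}g_N\gtrsim1$. ∎

The next lemma shows that such a frequency carries energy throughout $J$.

**Lemma 7.2.** *There is $R_*$ such that (7.1) implies*
$$
\max_{N/R_*\le L\le R_*N}\|u_L(t)\|_H\ge1/R_*\qquad\text{for every }t\in J .
$$

*Proof.* Suppose not, and rescale to $N=1$. We obtain solutions $u^n$ and times $t_n\in J_n$ with
$$
g_1(J_n)\ge c_*,\qquad A(J_n,1)\le C_*,\qquad\|u^n_L(t_n)\|_H\to0\ \text{ for every }L .
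$$
Pass to a diagonal subsequence along which all the quantities $c_L,z_L,x_L,g_L,T_{\mathbf N}$ converge. Denote their limits with a bar.

By Lemma 4.1 and dominated convergence, $\bar g_L=\sum_{N_0=L}\bar T_{\mathbf N}$. By (4.3),
$$
\bar c_L+\bar z_L+\bar x_L\lesssim\bar g_L\ \text{ for all }L,\qquad\bar z_L\lesssim L^{5/16}\ \text{ for }L\ge1 .
$$
By Fatou's lemma, $S(L):=\sum_{K\le L}\bar g_K\le C_*$ for $L\le1$. In particular $S(L)\to0$ as $L\to0$.

*Step 1: decay at low frequencies.* We claim that for $L\le1$,
$$
S(L)\lesssim L^{7/4}+\sum_{L\le K\le1}(L/K)^{7/4}S(K)^4. \tag{7.2}
$$
Consider the tuples with $N_0\le L$. By (4.4) and (3.1), those with $N_5\le L$ contribute $O(\sum_{K\le L}\bar g_K^5)=O(S(L)^4)$.

For the others, sum (4.5) over $N_0\le L$ and $N_5\ge\max(L,N_4)$. This gives the bound
$$
C\sum_{N_1\le\dots\le N_4}\min(1,L/N_4)^{7/4}\,\bar z_{N_1}\bar z_{N_2}\bar z_{N_3}\bar z_{N_4}.
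$$
Now $(\sum_{N\le K}\bar z_N)^4$ is $O(S(K)^4)$ for $K\le1$ and $O(K^{5/4})$ for $K>1$. This proves (7.2).

For $\tau>0$ let $Y_\tau=\sup_{L\le1}S(L)/(L^{3/2}+\tau)$, which is finite. Given $\varepsilon>0$, we have $S(K)^3\le\varepsilon$ for all but finitely many $K\le1$. So (7.2) gives $Y_\tau\le C_\varepsilon+C\varepsilon Y_\tau$, uniformly in $\tau$. Choose $\varepsilon$ small and let $\tau\to0$. We get
$$
\bar c_L+\bar g_L\lesssim L^{3/2}\qquad(L\le1). \tag{7.3}
$$
The constant here may depend on the sequence, which is harmless.

*Step 2: almost conservation of mass.* Fix $L\le1/2$ and let $\mu_n(t)=\|P_{>L}^{1/2}u^n(t)\|_2^2$. Then
$$
\mu_n(t_n)\lesssim\sum_{N\ge L}N^{-2}\|u_N^n(t_n)\|_H^2\to0 .
$$
Let $K<L$ and $v=u_{>K}$, dropping the index $n$. Since $\operatorname{Im}\langle F(v),v\rangle=0$,
$$
\tfrac12\mu'=\operatorname{Im}\langle F(u),u_{>L}\rangle=\operatorname{Im}\langle F(u)-F(v),u_{>L}\rangle-\sum_{K<N\le L}\operatorname{Im}\langle F(v),u_N\rangle .
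$$
For any $G$ we have $|\langle G,u_N\rangle|\lesssim N^{-2}\|P_NG\|_H(c_{N/2}+c_N+c_{2N})$. Integrate in time and let $n\to\infty$. Dominated convergence applies, by Lemma 4.1 and the bound $g_N\lesssim\max(1,N^{5/4})$. Using (7.3), we find
$$
\limsup_n\sup_{J_n}\mu_n\lesssim\sum_{N_0>L,\ N_1\le K}N_0^{-2}\,\bar T_{\mathbf N}+\sum_{N\le L}N^{-2}N^{3/2}N^{3/2}.
$$
The first sum is a tail of a convergent series, so it vanishes as $K\to0$. The second is $O(L)$.

For $N>L$ we have $\|u_N^n(t)\|_2^2\le\mu_n(t)$. Hence $\bar c_N^2\lesssim N^2L$. Letting $L\to0$ gives $\bar c_N=0$ for every $N$. By (4.5), every $\bar T_{\mathbf N}$ vanishes. Thus $\bar g_1=0$, contradicting $g_1(J_n)\ge c_*$. ∎

**Proof of (4.2).** Fix an integer $m\ge2$ with $m>C_*R_*^{5/2}/c_*$. Suppose $g(J)>m^k$ for some integer $k\ge1$.

We construct intervals $J=J_1\supset\dots\supset J_k$ with $g(J_i)>m^{k+1-i}$. Given $J_i$, let $N^{(i)}$ be a frequency satisfying (7.1) on $J_i$. Then
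$$
A(J_i,R_*^2N^{(i)})\le C_*R_*^{5/2}.
$$
So $J_i$ can be cut into $m$ intervals on each of which $A(\cdot,R_*^2N^{(i)})<c_*$. Let $J_{i+1}$ be one of these with $g(J_{i+1})\ge g(J_i)/m$.

On $J_{i+1}$ we have $g_N<c_*$ for all $N\le R_*^2N^{(i)}$. Therefore $N^{(i+1)}>R_*^2N^{(i)}$, and the $k$ frequency windows $[N^{(i)}/R_*,R_*N^{(i)}]$ are disjoint.

Take any $t\in J_k$. It lies in every $J_i$, so Lemma 7.2 gives
$$
kR_*^{-2}\le\sum_L\|u_L(t)\|_H^2\le2E .
$$
Hence $g(J)\le m^{2ER_*^2+1}$ for every compact subinterval $J$ of the lifespan. This is (4.2), and Theorem 1 follows as explained in Section 4. ∎
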